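\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\R}{\mathbb R}

\begin{document}

\title[Dimension of harmonic and equilibrium measures]{On the dimension of harmonic measure and of weighted equilibrium measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the harmonic measure of an arbitrary domain in $\R^n$, $n\ge3$, is concentrated on a set of Hausdorff dimension less than $n-1+1/6$, and less than $2+1/9$ if $n=3$. Thus the gain in Bourgain's dimension theorem is at least $5/6$ in every dimension. In particular, the upper bound $n-1+(n-2)/(n-1)$ conjectured by Bishop holds, but it is not sharp for any $n\ge3$. The same estimates are obtained for the minimizer of the Newtonian Gauss functional on an arbitrary set when the external field is superharmonic, and for its singular part when the Laplacian of the field is bounded from above. The proof rests on an integral inequality for positive subharmonic functions, which is derived by a contact set argument of Alexandrov--Bakelman--Pucci type. For $n=2$ it gives the sharp theorem of Jones and Wolff.
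\end{abstract}

\subjclass[2020]{Primary 31B15, 31C15; Secondary 28A78, 31B05}
\keywords{Minimum energy problems, external fields, balayage, harmonic measure, Hausdorff dimension, Bourgain's constant}

\maketitle

\section{Statement of the problem}

\subsection{Basic notation and general facts}
Fix $n\ge2$. We write $B(x,r)$ for open balls in $\R^n$, $B_r:=B(0,r)$, and $|E|$ for the Lebesgue measure of $E$. For a positive Radon measure $\mu$, let $S(\mu)$ be its support, $\mu^{\rm sing}$ its singular part with respect to the Lebesgue measure, and
\[\dim\mu:=\inf\bigl\{\dim_HX:\ X\text{ is Borel and $\mu$ is concentrated on }X\bigr\}\]
its ({\it upper Hausdorff\/}) {\it dimension}.

Two classical facts will be needed. First, for every $d\ge0$ the Borel set
\[X_d(\mu):=\Bigl\{x:\ \limsup_{r\to0}\,r^{-d'}\mu(B(x,r))=\infty\text{ \ for all }d'>d\Bigr\}\]
satisfies
\begin{equation}\label{Xd}
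\dim_HX_d(\mu)\le d,
\end{equation}
see \cite[Theorem~6.9]{Mat}. Second, if $v$ is subharmonic near the closure of $B(x,r)$ and $v(x)$ is finite, then the mean value of $v$ over $\partial B(x,r)$ equals
\begin{equation}\label{Jen}
v(x)+\frac1{s_n}\int_0^r\frac{(\Delta v)(B(x,t))}{t^{n-1}}\,dt,
\end{equation}
where $s_n$ is the area of the unit sphere \cite[Chapter~3]{HK}.

\subsection{Statement of the problem}
Let $n\ge3$, and let
\[U^\mu(x):=\int|x-y|^{2-n}\,d\mu(y)\]
be the Newtonian potential of $\mu$. Given a set $A\subset\R^n$ and a Borel function $f$ on $\overline A$ (an {\it external field}), the {\it Gauss variational problem} is to minimize
\[I_f(\mu):=\int U^\mu\,d\mu+2\int f\,d\mu\]
among the probability measures of finite energy that are concentrated on $A$ and integrate $f$. There is at most one minimizer, denoted by $\lambda_{A,f}$ and called the {\it weighted equilibrium measure}.

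N.~Zorii \cite{Z} studied this problem for all Riesz kernels. For the field $f=-U^\delta$ of an attracting charge $\delta$ of mass at most $1$, she found when $\lambda_{A,f}$ exists, and represented it as the balayage $\delta^A$ plus a multiple of the capacitary measure of $A$ \cite[Theorem~2.7]{Z}. She also determined $S(\lambda_{A,f})$ \cite[Theorem~2.19]{Z}, answering a question of Ohtsuka.

For a rough conductor, however, the support says little about where the charge actually lies (see Example~\ref{ex}). This leads to the following question.

\begin{problem}\label{pr}
How large can $\dim\lambda_{A,f}$ be, if nothing is assumed about $A$?
\end{problem}

The basic case is that of a closed set $A$ and a unit point charge $\delta=\varepsilon_{x_0}$, $x_0\notin A$. Then $\delta^A$ is the {\it harmonic measure} $\omega_\Omega^{x_0}$ of the component $\Omega$ of $\R^n\setminus A$ that contains $x_0$. Problem~\ref{pr} thus includes the problem of estimating {\it Bourgain's constant}
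\[b_n:=n-\sup_\Omega\,\dim\omega_\Omega^{x_0},\]
where $\Omega$ ranges over all Greenian domains in $\R^n$. (This definition makes sense for $n=2$ as well. For $n\ge3$, every domain is Greenian.)

\subsection{What is known about $b_n$?}\label{known}
In the plane, $b_2=1$. This is the theorem of P.~Jones and T.~Wolff \cite{JW}, which was preceded by N.~Makarov's theorem for simply connected domains \cite{Mak}. For $n\ge3$, J.~Bourgain \cite{Bo} proved that $b_n>0$, whereas Wolff's snowflake domains \cite{W} show that $b_n<1$ (see also \cite{LVV}). C.~Bishop \cite{Bi} conjectured that
\begin{equation}\label{Bish}
\sup_\Omega\,\dim\omega_\Omega^{x_0}=n-1+\frac{n-2}{n-1},\quad\text{that is,}\quad b_n=\frac1{n-1}.
\end{equation}
The best earlier lower bounds known to us are due to M.~Badger and A.~Genschaw \cite{BG}:
\begin{equation}\label{BGb}
b_3\ge10^{-15},\qquad b_4\ge2\cdot10^{-26},\qquad b_n\ge c\,n^{-2n(n-1)}/\log n.
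\end{equation}

\section{Main results}

$\bullet$ Throughout the paper, a number $q\ge2$ is called {\it admissible} if
\begin{equation}\label{adm}
\frac{2\log q}{q-1}\ge\frac{n-2}{n-1},
\end{equation}
and we put
\begin{equation}\label{dn}
d_n:=n-1+\inf_{q\ \text{admissible}}\ \frac{q-1}{4q\log q-q+1}.
\end{equation}

For $n=2$, every $q\ge2$ is admissible. Since $\log10>9/4$, the value $q=10$ is admissible for $n=3$. Since $\log(7/2)>5/4$, the value $q=7/2$ is admissible for all $n$. The same two numerical inequalities give
\begin{equation}\label{num}
d_2=1,\qquad d_3<2+\frac19,\qquad d_n<n-1+\frac16\text{ \ for all }n.
\end{equation}

\subsection{Harmonic measure}

\begin{theorem}\label{th-harm}
For every Greenian domain $\Omega\subset\R^n$, $n\ge2$, and every $x_0\in\Omega$,
\[\dim\omega_\Omega^{x_0}\le d_n.\]
In particular, $b_3>8/9$, and $b_n>5/6$ for all $n$.
\end{theorem}

As $(n-2)/(n-1)\ge1/2$ for $n\ge3$, this settles conjecture (\ref{Bish}).

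\begin{corollary}\label{cor}
For every $n\ge3$, the inequality ``$\le$'' in the first relation of {\rm(\ref{Bish})} is true, whereas the equality is false.
\end{corollary}

\subsection{Weighted equilibrium measures}
For a constant $\kappa\ge0$, we write $\Delta f\le\kappa$ if $f-\kappa|x|^2/(2n)$ is superharmonic, and $\Delta u\ge-\kappa$ if $u+\kappa|x|^2/(2n)$ is subharmonic.

\begin{theorem}\label{th-gauss}
Let $n\ge3$, and let $A\subset\R^n$ be arbitrary. Assume that every point of $\overline A$ has a neighborhood in which $f$ is defined and $\Delta f\le\kappa$ for some constant $\kappa$. If $\lambda_{A,f}$ exists, then
\[\dim\lambda_{A,f}^{\rm sing}\le d_n.\]
If $f$ is superharmonic near $\overline A$, then $\dim\lambda_{A,f}\le d_n$.
\end{theorem}

The first assertion applies to all $f\in C^2(\R^n)$. The second applies to $f=0$, and to the potential of any bounded signed charge whose support is disjoint from $\overline A$.

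\begin{remark}
The hypothesis on $f$ cannot be omitted. If $\delta$ is any probability measure of finite energy concentrated on $A$, and $f=-U^\delta$, then $\lambda_{A,f}=\delta$.
\end{remark}

\begin{example}\label{ex}
Let $A\subset\R^3$ be the Cartesian cube of a Cantor set that has positive length near each of its points, and let $f=-U^{\varepsilon_{x_0}}$, $x_0\notin A$. By \cite[Theorems~2.7, 2.19]{Z}, $\lambda_{A,f}$ exists, and its support is the whole of $A$, a set of positive volume. By Theorem~\ref{th-gauss}, all of the charge lies on a set of dimension less than $2+1/9$.
\end{example}

\subsection{Zeros of nonnegative subharmonic functions}
Both theorems will be deduced from the following local result.

\begin{theorem}\label{th-sub}
Let $D\subset\R^n$, $n\ge2$, be open, let $u:D\to[0,\infty)$ satisfy $\Delta u\ge-\kappa$, and let $\omega$ denote the positive measure $\Delta u+\kappa\,dx$.
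\begin{itemize}
\item[{\rm(a)}] Let $Z$ consist of all $x\in D$ such that $u(y)=O(|y-x|^\sigma)$ near $x$ for some $\sigma>d_n-n+2$. Then $\omega^{\rm sing}(Z)=0$.
\item[{\rm(b)}] The restriction of $\omega^{\rm sing}$ to $\{u=0\}$ is concentrated on $X_{d_n}(\omega)$.
\end{itemize}
If $\kappa=0$, both assertions hold with $\omega$ in place of $\omega^{\rm sing}$.
\end{theorem}

\subsection{Remark}
For $n=2$, Theorem~\ref{th-harm} is the Jones--Wolff theorem, and only the proof is different. For $n\ge3$, the results are new to the best of our knowledge; compare (\ref{num}) with (\ref{BGb}).

We use two earlier ideas. One is to detect dimension through the integral of $\log|\nabla u|$ against harmonic measure, $u$ being the Green function; it comes from L.~Carleson \cite{Ca} and from \cite{JW,W}. The other is the Alexandrov--Bakelman--Pucci method, in the form of sliding paraboloids used by X.~Cabr\'e \cite{Cab} and O.~Savin \cite{Sa}. Bourgain's iteration over cubes is not used.

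Here is an informal explanation of why the gain does not depend on $n$. If a paraboloid with Hessian $MI$ lies above a function $u\ge0$ and touches it at $x$, then $|\nabla u(x)|^2\le2Mu(x)$. If $u$ is subharmonic, the map sending the point of contact to the vertex has Jacobian at most $1$. Hence $|\{|\nabla u|^2>2Mu\}|\le1/M$ when $\Delta u$ has mass $1$. Now suppose that $u$ grows like $r^\sigma$ at distance $r$ from the boundary, which corresponds to the dimension $n-2+\sigma$. Down to the scale $r$, the integral of $|\nabla u|^2/u$ is about $\sigma\log(1/r)$, while the integrand reaches the size $r^{\sigma-2}$. So $\sigma\le2(2-\sigma)$, and the dimension is at most $n-2/3$. In the actual proof we replace paraboloids by a better family of test functions, and we keep track of the amount by which the Jacobian differs from $1$.

\section{Preliminary results}

$\bullet$ In this section an admissible $q$ is fixed, and
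\[\beta:=\frac{q-1}2,\qquad a:=\frac{\log q}{q-1},\qquad b:=\frac1{2q},\qquad\theta:=\frac{n-2}{n-1}.\]
We also put
\[\tau(s):=\frac1{1+\beta s},\qquad m(s):=\frac{\tau(s)}s,\qquad\varphi(z):=\Bigl(1+\frac z{n-1}\Bigr)_+^{n-1}.\]
Note that $\tau(2)=2b$, $m(2)=b$, and $\int_0^2\tau\,ds=2a$. Hence $2b<a<1$. Condition (\ref{adm}) means that $2a\ge\theta$.

\subsection{An inequality in one variable}
For $\eta\in\R$, define
\[j(s,\eta):=\frac{\bigl(1+\beta s(2-s)-s\eta\bigr)_+}{1+2\beta s}\,\varphi(s\eta)\text{ \ if }0<s<2,\]
and $j(s,\eta):=0$ if $s\ge2$.

\begin{lemma}\label{l-one}
For every $\eta\in\R$,
\begin{equation}\label{one}
\int_0^\infty\bigl(1-j(s,\eta)\bigr)|m'(s)|\,ds\ge(a-b)+(1-a)(1-2\eta).
\end{equation}
\end{lemma}

\begin{proof}
The integral converges absolutely, because $1-j=O(s^2)$ as $s\to0$. The set where $j>0$ is an interval $(0,S)$ with $0<S\le2$.\smallskip

{\it Step 1.} For $0<s\le2$, put
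\begin{align*}
R(s)&:=\int_s^2\tau(s')\,ds',\\
k(s)&:=(2-\theta)bs+R(s)-\bigl(\theta+(1-\theta)s\bigr)\tau(s),\\
V(s)&:=m(s)(1-s+s\eta)-\eta R(s)-b(s\eta-1).
\end{align*}
Let $s\in(0,S)$, and let $\varphi,\varphi'$ be evaluated at $s\eta$. We have $\varphi=(1+(1-\theta)s\eta)\varphi'$. Also, $|m'|=(1+2\beta s)m^2$, which gives
\[j|m'|=\bigl[-m'(1-s+s\eta)+m(1-2\eta)\bigr]\varphi.\]
Therefore,
\begin{align*}
\frac d{ds}\bigl[m(1-s+s\eta)\varphi\bigr]&=-j|m'|+\tau\eta(\theta\eta-1)\varphi',\\
\frac d{ds}\bigl[-\eta R\varphi\bigr]&=\bigl[\tau\eta+\eta^2\bigl((1-\theta)s\tau-R\bigr)\bigr]\varphi',\\
\frac d{ds}\bigl[-b(s\eta-1)\varphi\bigr]&=-(2-\theta)bs\eta^2\varphi'.
\end{align*}
Adding these yields $\frac d{ds}(V\varphi)=-j|m'|-\eta^2k\varphi'$. As $s\to0$, the difference $m-V\varphi$ tends to $1-2\eta+2a\eta-b$, which is the right-hand side of (\ref{one}). Thus (\ref{one}) is equivalent to
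\begin{equation}\label{rem}
V(S)\varphi(S\eta)+\eta^2\int_0^Sk(s)\varphi'(s\eta)\,ds\ge0.
\end{equation}

{\it Step 2.} We claim that $k\ge0$ on $[0,2]$, and that $k$ is nonincreasing on $[1,2]$. We have $k(0)=2a-\theta\ge0$, $k(2)=0$, and
\[k'=(2-\theta)b-\tau+c\tau^2,\quad\text{where }c:=\theta(1+\beta)-1.\]
If $c\le0$, then $k'\le2b-\tau\le0$, and the claim follows. If $c>0$, then $k'$ is a convex function of $\tau$, so the set $\{k'\le0\}$ is an interval. It contains $2$, because $k'(2)=-(1-\theta/2)/q^2$. It also contains $1$. Indeed, since $b(1+\beta)^2\le(2+\beta)/4$ and $\theta\beta\le\log q$,
\begin{align*}
(1+\beta)^2k'(1)&=(2-\theta)\bigl(b(1+\beta)^2-1\bigr)-(1-\theta)\beta\\
&\le\frac{(3\theta-2)\beta}4-\frac{2-\theta}2\le\frac{3\log q-q-1}4\le\frac{3\log3-4}4<0.
\end{align*}
So there is $s_0\in[0,1]$ such that $k$ is nondecreasing on $[0,s_0]$ and nonincreasing on $[s_0,2]$. This proves the claim.\smallskip

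{\it Step 3.} Since $V(2)=0$, Step~2 gives (\ref{rem}) if $S=2$ or $\varphi(S\eta)=0$. In the remaining case,
\[t:=2-S>0\quad\text{and}\quad X:=S\eta=1+\beta St.\]
Write $\tau$ for $\tau(S)$. By the convexity of the function $\tau(\cdot)$,
\[\xi:=\frac t2\Bigl(\tau+\frac1q\Bigr)-R(S)\ge0.\]
Using the identities $m(S)(1-S+X)=t/S$ and $2/q-S\tau=t\tau/q$, we find that
\[SV(S)-X\xi=\frac t2\Bigl(2-X\tau-\frac{1+2\beta S}q\Bigr)=\frac t2\,\beta(S-1)\Bigl(S\tau-\frac2q\Bigr),\]
that is,
\begin{equation}\label{VS}
V(S)=\eta\xi-bt\tau\cdot\frac{\beta t(S-1)}S.
\end{equation}
Likewise,
\begin{equation}\label{kS}
k(S)=bt\tau-\xi+(1-\theta)bt\tau(1+\beta t)\ge bt\tau-\xi.
\end{equation}

If $S\le1$, then $V(S)\ge0$, and (\ref{rem}) holds. Let $S>1$, and put $\zeta:=1-\varphi(\eta)/\varphi(X)\in[0,1]$. Since $\varphi(z)/(1+z)$ is nondecreasing for $z\ge0$,
\begin{equation}\label{zeta}
\eta\zeta\ge\eta\Bigl(1-\frac{1+\eta}{1+X}\Bigr)=\frac{S-1}{S^2}\cdot\frac{X^2}{1+X}\ge\frac{S-1}{S^2}(X-1)=\frac{\beta t(S-1)}S.
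\end{equation}
By Step~2,
\[\eta^2\int_0^Sk\varphi'\,ds\ge\eta^2k(S)\int_1^S\varphi'(s\eta)\,ds=\eta\zeta k(S)\varphi(X).\]
In view of (\ref{VS})--(\ref{zeta}), the left-hand side of (\ref{rem}) is therefore at least $\eta\xi(1-\zeta)\varphi(X)\ge0$.
\end{proof}

\subsection{The contact map}
$\bullet$ In the rest of this section, $W$ is a smooth function in a neighborhood of $\overline{B_2}$ such that
\begin{equation}\label{W}
0<W\le1,\qquad\Delta W\ge-1,
\end{equation}
and $\chi\in C_0^\infty(B_1)$, $0\le\chi\le1$. Constants $C$, as well as those implicit in $O(\cdot)$, depend only on $n$, $q$, and $\chi$.

Let $\nu:=\nabla W/|\nabla W|$, with $\nu:=(1,0,\dots,0)$ at critical points, and put
\begin{equation}\label{phL}
p:=\frac{|\nabla W|^2}W,\qquad h:=\langle\nabla^2W\,\nu,\nu\rangle,\qquad\Lambda:=1+p+4n|\nabla^2W|.
\end{equation}
For $M>0$, let $s=s_M(x)$ be the nonnegative root of $s(1+\beta s)=p(x)/M$. It is a smooth function of $x$. Writing $\tau=\tau(s)$, so that $s=\tau p/M$, define
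\begin{gather*}
T_M(x):=x-\frac\tau M\nabla W(x),\\
J_M(x):=\frac{\bigl(1+\beta s(2-s)-\tau h/M\bigr)_+}{1+2\beta s}\,\varphi\Bigl(\frac{\tau(h-\Delta W)}M\Bigr)\,1_{\{s<2\}}.
\end{gather*}

\begin{lemma}\label{l-abp}
For every $M\ge1$,
\[\int\chi\,dx\le\int_{B_2}\chi(T_M(x))\,J_M(x)\,dx.\]
\end{lemma}

\begin{proof}
For $y\in B_1$, consider the function
\[\Phi_y(x):=W(x)^{q-1}\Bigl(W(x)-\frac{qM}2|x-y|^2\Bigr).\]
Its gradient is $-qMW^{q-1}F(x,y)$, where
\[F(x,y):=x-y-\Bigl(\frac1M-\frac{\beta|x-y|^2}{W(x)}\Bigr)\nabla W(x).\]
For $y=T_M(x)$ we have $M|x-y|^2/W=s\tau$. As $1-\beta s\tau=\tau$, it follows that $F(x,T_M(x))\equiv0$. At the point $(x,T_M(x))$,
\[D_xF=P:=I-\frac\tau M\nabla^2W+\beta s(2-s)\,\nu\otimes\nu,\qquad D_yF=-I-2\beta s\,\nu\otimes\nu.\]
Consequently, $\det DT_M=\det P/(1+2\beta s)$.

Let $\Gamma$ consist of all $x\in B_2$ at which $s<2$ and $P$ is positive semidefinite. At such a point, apply Hadamard's inequality in an orthonormal basis starting with $\nu$, and then the arithmetic--geometric mean inequality to the last $n-1$ diagonal entries of $P$. Their sum is $n-1+\tau(h-\Delta W)/M$, and so
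\[0\le\det DT_M\le J_M\text{ \ on }\Gamma.\]
By the area formula, it remains to show that $T_M(\Gamma)\supset B_1$.

Fix $y\in B_1$. We have $\Phi_y(y)>0$, while $\Phi_y\le0$ on $\partial B(y,1)$ because $qM\ge2$. Hence $\Phi_y$ attains a positive maximum at some $x\in B(y,1)$. The positivity of $\Phi_y(x)$ means that
\[\tau_0:=1-\beta M|x-y|^2/W(x)>1/q,\]
and $F(x,y)=0$ means that $x-y=\tau_0\nabla W(x)/M$. With $s_0:=\tau_0p(x)/M$, these relations give $\tau_0=1-\beta s_0\tau_0$. Thus $\tau_0=\tau(s_0)$, $s_0=s_M(x)<2$, and $y=T_M(x)$. Finally, the Hessian $\nabla^2\Phi_y(x)=-qMW^{q-1}P$ is negative semidefinite, so $x\in\Gamma$.
\end{proof}

\subsection{An integral inequality}
We now integrate Lemma~\ref{l-abp} with respect to $M$.

\begin{theorem}\label{th-key}
Under assumption {\rm(\ref{W})},
\begin{multline}\label{key}
(a-b)\int\chi p\,dx\le a\int\chi\,\Delta W\log\Lambda\,dx+(1-a)\int\chi\,(\Delta W)_+\log\frac\Lambda p\,dx\\
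+C\int_{B_2}\bigl(|\Delta W|+\Lambda^{3/4}\bigr)\,dx.
\end{multline}
{\rm(}The second integrand on the right is nonnegative, and $0\cdot\infty:=0$.{\rm)}
\end{theorem}

\begin{proof}
{\it Step 1.} Let $J_M^0$ be given by the same formula as $J_M$, but with $\Delta W$ replaced by $0$. Put $z:=\tau h/M$.

Let $M\ge1$. Then $-\tau\Delta W/M\le1/M$, so $J_M>0$ is possible only if $-n\le z\le1+\beta$. As $\varphi$ is nondecreasing and locally Lipschitz,
\begin{equation}\label{J1}
0\le J_M\le C\quad\text{and}\quad J_M\le J_M^0+C/M\quad\text{for }M\ge1.
\end{equation}
Let now $M\ge\Lambda$. Then $s<1$, the arguments of $\varphi$ in $J_M$ and $J^0_M$ lie in $[-1/2,1/2]$, and the quantities $s$, $z$, $1-\tau$, and $\Delta W/M$ are all $O(\Lambda/M)$. The first factor in $J_M$ equals $1-z+O(\Lambda^2/M^2)$. Since $\varphi(0)=\varphi'(0)=1$, we get
\begin{equation}\label{J2}
J_M^0=1+O\Bigl(\frac{\Lambda^2}{M^2}\Bigr),\quad J_M=J_M^0-\frac{\Delta W}M+O\Bigl(\frac{\Lambda|\Delta W|}{M^2}\Bigr)\quad\text{for }M\ge\Lambda.
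\end{equation}
In particular, the integral
\[H(x):=\int_1^\infty\Bigl(1-J_M(x)-\frac{\Delta W(x)}M\Bigr)\,dM\]
converges absolutely and uniformly on $B_2$.\smallskip

{\it Step 2.} We estimate $\int\chi H\,dx$ from above. Since $|\nabla W|^2\le p$, Taylor's formula gives
\[\chi\circ T_M\le\chi-\frac\tau M\langle\nabla\chi,\nabla W\rangle+\frac{Cp}{M^2}.\]
Combining this with Lemma~\ref{l-abp} and with $\int\chi\Delta W\,dx=-\int\langle\nabla\chi,\nabla W\rangle\,dx$, we obtain
\[\int\chi\Bigl(1-J_M-\frac{\Delta W}M\Bigr)dx\le C\int_{B_2}\Bigl(\frac{\sqrt p}M\,|1-\tau J_M|+\frac{pJ_M}{M^2}\Bigr)dx.\]
By (\ref{J1}) and (\ref{J2}), $|1-\tau J_M|\le C\min(1,\Lambda/M)$. Moreover, $J_M=0$ unless $M>p/(2q)$. Hence the integral over $M\ge1$ of the last integrand is at most $C\sqrt\Lambda\,(1+\log\Lambda)$. By Fubini's theorem,
\begin{equation}\label{Hup}
\int\chi H\,dx\le C\int_{B_2}\Lambda^{3/4}\,dx.
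\end{equation}

{\it Step 3.} We estimate $H$ from below. Use (\ref{J1}) for $1\le M\le\Lambda$, (\ref{J2}) for $M\ge\Lambda$, and $1-J_M^0\le1$ for $M\le1$. This gives
\[H\ge\int_0^\infty(1-J_M^0)\,dM-1-(\Delta W+C)\log\Lambda-C|\Delta W|.\]
At a point where $p>0$, we have $M=p\,m(s)$ and $J_M^0=j(s,h/p)$. So, by Lemma~\ref{l-one},
\[\int_0^\infty(1-J_M^0)\,dM\ge(a-b)p+(1-a)(p-2h).\]
This also holds almost everywhere on $\{p=0\}$, for $\nabla^2W=0$ almost everywhere on that set, and then both sides vanish. Together with (\ref{Hup}), this yields
\begin{multline}\label{pre}
(a-b)\int\chi p\,dx+(1-a)\int\chi(p-2h)\,dx\\
\le\int\chi\,\Delta W\log\Lambda\,dx+C\int_{B_2}\bigl(|\Delta W|+\Lambda^{3/4}\bigr)\,dx.
\end{multline}

{\it Step 4.} For $0<\varepsilon\le\inf_{B_2}W$, put $p_\varepsilon:=(|\nabla W|^2+\varepsilon)/W$. Then $p\le p_\varepsilon\le\Lambda$ and
\[-\langle\nabla W,\nabla\log p_\varepsilon\rangle=p-2h_\varepsilon,\quad\text{where }h_\varepsilon:=\frac{h|\nabla W|^2}{|\nabla W|^2+\varepsilon}.\]
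Also, $|\nabla W|\,|\log p_\varepsilon|\le\sqrt{p_\varepsilon}\,|\log p_\varepsilon|\le C\Lambda^{3/4}$. Integration by parts therefore gives
\begin{align*}
\int\chi(p-2h_\varepsilon)\,dx&\ge\int\chi\,\Delta W\log p_\varepsilon\,dx-C\int_{B_2}\Lambda^{3/4}\,dx\\
&\ge\int\chi\Bigl(\Delta W\log\Lambda-(\Delta W)_+\log\frac\Lambda p\Bigr)dx-C\int_{B_2}\Lambda^{3/4}\,dx.
\end{align*}
As $\varepsilon\to0$, $h_\varepsilon\to h$ boundedly and almost everywhere. Substituting the limiting inequality into (\ref{pre}) proves (\ref{key}).
\end{proof}

\section{Proofs of the main results}

\subsection{Zeros of high order}
We apply Theorem~\ref{th-key} to a regularization of $u$ that is chosen so that the term with $\log(\Lambda/p)$ is negligible.

\begin{lemma}\label{l-main}
Let $u$, $\kappa$, and $\omega$ be as in Theorem~{\rm\ref{th-sub}}, with $\overline{B_4}\subset D$, $u\le1/4$ on $B_4$, and $\kappa\le1/2$. Let $d_n-n+2<\sigma<2$, and let $E\subset B_1$ be a compact set such that, for some $K>0$,
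\begin{equation}\label{van}
u(y)\le K|y-x|^\sigma\text{ \ for all $x\in E$ and $y\in B_4$.}
\end{equation}
Then $\omega(E)\le C(n,\sigma)\,\kappa\,|E|$.
\end{lemma}

\begin{proof}
The quotient in (\ref{dn}) equals $b/(2a-b)$. We can therefore choose an admissible $q$, depending only on $n$ and $\sigma$, such that $\sigma>2a/(2a-b)$, that is,
\begin{equation}\label{cstar}
c_*:=(a-b)\sigma-a(2-\sigma)>0.
\end{equation}
Fix $\chi\in C_0^\infty(B_1)$ with $0\le\chi\le1$ and $\chi=1$ near $E$, and put
\[e_\chi:=\int\chi\,d\omega-\omega(E)+2\kappa\int\chi\,dx.\]
Below, $\rho\to0$, $L:=\log(1/\rho)$, and $t\in[0,1]$ is a parameter to be chosen in Step~4. All constants and error terms are uniform in $t$, and constants do not depend on $\rho$.\smallskip

{\it Step 1. Regularization.} Let $\psi$ be the standard mollifier, equal to a constant multiple of $\exp(-1/(1-|x|^2))$ in $B_1$ and to $0$ elsewhere, and let $\psi_\rho:=\rho^{-n}\psi(\cdot/\rho)$. On $B_3$, define
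\[v:=u*\psi_\rho+t\rho^2(x_1+3),\qquad Q:=\omega*\psi_\rho.\]
Then $\Delta v=Q-\kappa$, and $Q=O(\rho^{-2})$ because $u$ is bounded. Let $E_\rho$ be the closed $\rho$-neighborhood of $E$. By (\ref{van}),
\[v\le\varepsilon:=(4K+6)\rho^\sigma\text{ \ on }E_\rho.\]

Fix a smooth convex function $\Psi$ with $\Psi=1$ on $(-\infty,1]$ and $\Psi'=1$ on $[2,\infty)$, and put
\[W:=\varepsilon\Psi(v/\varepsilon)+v/L.\]
For small $\rho$ we have $\varepsilon\le W\le1$ on $B_3$, and $W\to u$ in $L^1(B_3)$. Moreover,
\[\nabla W=w\nabla v,\qquad\Delta W=g+w(Q-\kappa),\]
where
\[w:=\Psi'(v/\varepsilon)+1/L\in[1/L,2],\qquad g:=\varepsilon^{-1}\Psi''(v/\varepsilon)|\nabla v|^2\ge0.\]
Since $w=1/L$ on $E_\rho$,
\begin{equation}\label{DW}
g-2\kappa\le\Delta W\le g+Q_0,\quad\text{where }Q_0:=\bigl(1_{B_3\setminus E_\rho}+1/L\bigr)Q.
\end{equation}
In particular, $W$ satisfies (\ref{W}). Let $p$ and $\Lambda$ be given by (\ref{phL}). Note that $Q_0$ does not depend on $t$.

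As $\int_{E_\rho}Q\,dx\ge\omega(E)$, we have
\begin{equation}\label{Q0}
\int\chi Q_0\,dx\le\int\chi\,d\omega-\omega(E)+o(1)\le e_\chi+o(1).
\end{equation}
Also, $\int\chi\Delta W\,dx=\int W\Delta\chi\,dx\to\int\chi\,d\omega-\kappa\int\chi\,dx$. Hence, by (\ref{DW}) and the first inequality in (\ref{Q0}),
\begin{equation}\label{G}
G:=\int\chi g\,dx\ge\omega(E)-e_\chi-o(1).
\end{equation}

{\it Step 2. The error terms.} We claim that
\begin{equation}\label{err}
\int_{B_2}\bigl(|\Delta W|+g\bigr)\,dx=O(1),\qquad\int_{B_2}\Lambda\,dx=O(L).
\end{equation}
Take $\chi_1\in C_0^\infty(B_3)$ with $\chi_1\ge0$ and $\chi_1=1$ on $B_2$. Since $0\le g\le\Delta W+1$ and $\int\chi_1\Delta W\,dx=\int W\Delta\chi_1\,dx=O(1)$, we have $\int\chi_1(|\Delta W|+g)\,dx=O(1)$. This gives the first bound.

Next, $\Delta(W\log W-W)=\Delta W\log W+p$, and $W\log W-W$ is bounded. Thus
\begin{equation}\label{fish}
\int\chi_1p\,dx=\int\chi_1\,\Delta W\log\frac1W\,dx+O(1),
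\end{equation}
which is $O(L)$. The same identity holds with $\chi$ in place of $\chi_1$.

Finally, $|\nabla^2W|\le2|\nabla^2v|+g$. Let $N$ be the fundamental solution of the Laplacian. In $B_3$, $u$ differs from $N*(\omega|_{B_3})$ by a smooth function, and $|\nabla^2(N*\psi_\rho)(x)|\le C(\rho+|x|)^{-n}$. So $\int_{B_2}|\nabla^2v|\,dx=O(L)$, and (\ref{err}) is proved.

By (\ref{err}) and H\"older's inequality, the last term in (\ref{key}) is $O(L^{3/4})$. Furthermore, $F\log(\Lambda/F)\le F\log L+\Lambda/L$ for every $F\ge0$. Hence
\begin{equation}\label{jens}
\int\chi F\log\frac\Lambda F\,dx\le O(\log L)\text{ \ for $F=g$ and for $F=Q_0$.}
\end{equation}

{\it Step 3. The contribution of $g$.} On $\{g>0\}$ we have $v\le2\varepsilon$ and $W\le4\varepsilon$. By (\ref{DW}) and (\ref{fish}), therefore,
\begin{equation}\label{e1}
\int\chi p\,dx\ge\sigma GL-2e_\chi L-O(1).
\end{equation}
On the same set, $p\ge|\nabla v|^2/(4\varepsilon L^2)$, so $g\le CL^2p$. By (\ref{jens}),
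\begin{equation}\label{e2}
\int\chi g\log\frac\Lambda p\,dx=O(\log L).
\end{equation}
For every $\vartheta\in(0,1)$ we have $|\nabla\psi|\le C_\vartheta\psi^{1-\vartheta}$. Since $0\le u\le1$, H\"older's inequality yields
\[|\nabla(u*\psi_\rho)(x)|\le\frac{C_\vartheta}\rho\int_{B_1}\bigl(u(x-\rho y)\psi(y)\bigr)^{1-\vartheta}dy\le\frac{C'_\vartheta}\rho\,v(x)^{1-\vartheta}.\]
Thus $g\le C''_\vartheta\rho^{-2}\varepsilon^{1-2\vartheta}$. As $\vartheta$ is arbitrary, $\log g\le(2-\sigma)L+o(L)$ uniformly, and (\ref{jens}) gives
\begin{equation}\label{e3}
\int\chi g\log\Lambda\,dx\le(2-\sigma)GL+o(L).
\end{equation}

{\it Step 4. The contribution of $Q_0$.} As $\log Q_0\le2L+O(1)$, it follows from (\ref{Q0}) and (\ref{jens}) that
\begin{equation}\label{e4}
\int\chi Q_0\log\Lambda\,dx\le2e_\chi L+o(L).
\end{equation}
At each point, $\partial v/\partial x_1$ is an affine function of $t$ with slope $\rho^2$. Hence
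\[\int_0^1\log^+\frac1{|\nabla v|}\,dt\le2L+2.\]
By Fubini's theorem, we can choose $t=t(\rho)$ so that
\[\int\chi Q_0\log^+\frac1{|\nabla v|}\,dx\le(2L+2)\int\chi Q_0\,dx.\]
Since $1/p\le L^2/|\nabla v|^2$, this together with (\ref{Q0}) and (\ref{e4}) gives
\begin{equation}\label{e5}
\int\chi Q_0\log\frac\Lambda p\,dx\le6e_\chi L+o(L).
\end{equation}

{\it Step 5. Conclusion.} Both $\log\Lambda$ and $\log(\Lambda/p)$ are nonnegative. So in the first two integrals on the right of (\ref{key}) we may replace $\Delta W$ and $(\Delta W)_+$ by $g+Q_0$. Substituting (\ref{e1})--(\ref{e5}) and dividing by $L$, we obtain
\[c_*G\le10e_\chi+o(1).\]
By (\ref{cstar}) and (\ref{G}), $\omega(E)\le(1+10/c_*)\,e_\chi$. When the support of $\chi$ shrinks to $E$, $e_\chi$ tends to $2\kappa|E|$. This proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{th-sub}}
(a) The assertion is local, and $u$ is locally bounded. After a translation, a dilation, and a multiplication of $u$ by a positive constant, it suffices to treat $Z\cap B_{1/2}$ under the normalization of Lemma~\ref{l-main}. Choose $\sigma_i<2$ strictly decreasing to $d_n-n+2$, and put
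\[E_i:=\bigl\{x\in\overline{B_{1/2}}:\ u(y)\le i|y-x|^{\sigma_i}\text{ for all }y\in B_4\bigr\},\quad i\in\mathbb N.\]
These sets are compact, and their union is $Z\cap\overline{B_{1/2}}$. Applying Lemma~\ref{l-main} to the compact subsets of $E_i$ shows that $\omega|_{E_i}$ is absolutely continuous, and that it vanishes if $\kappa=0$. This proves (a).

(b) By (a), it is enough to show that every $x\notin X_{d_n}(\omega)$ with $u(x)=0$ belongs to $Z$. For such a point, $\omega(B(x,r))=O(r^{n-2+\sigma})$ for some $\sigma\in(d_n-n+2,2)$. Apply (\ref{Jen}) to the subharmonic function
\[v:=u+\kappa|\cdot-x|^2/(2n)\ge0.\]
Its means over the spheres of radius $r$ centered at $x$, and hence over the corresponding balls, are $O(r^\sigma)$. If $|y-x|=r$, then $v(y)$ does not exceed the mean of $v$ over $B(y,r)$, which is at most $2^n$ times its mean over $B(x,2r)$. Thus $u(y)\le v(y)=O(|y-x|^\sigma)$, and $x\in Z$.\qed

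\subsection{Proof of Theorem~\ref{th-harm}}
Extend the Green function of $\Omega$ with pole $x_0$ by zero, and let $u$ be the upper semicontinuous regularization of this extension. We use the following classical facts (see \cite[Chapters~5, 6]{AG} or \cite[Chapter~IV]{L}). The function $u\ge0$ is subharmonic in $D:=\R^n\setminus\{x_0\}$. Its Laplacian in $D$ is a positive multiple of $\omega_\Omega^{x_0}$. It vanishes on $\partial\Omega$ outside a polar set, and $\omega_\Omega^{x_0}$ does not charge polar sets.

Hence $\omega_\Omega^{x_0}$ is concentrated on $\{u=0\}$. The theorem now follows from Theorem~\ref{th-sub}(b) with $\kappa=0$, together with (\ref{Xd}) and (\ref{num}).\qed

\subsection{Proof of Theorem~\ref{th-gauss}}
Write $\lambda:=\lambda_{A,f}$. If $\zeta$ is a bounded Borel function with $\int\zeta\,d\lambda=0$, then $(1+t\zeta)\lambda$ competes in the Gauss problem for small $|t|$. So $\int(U^\lambda+f)\zeta\,d\lambda=0$. It follows that $U^\lambda+f=c$ holds $\lambda$-a.e.\ for a finite constant $c$ (cf.\ \cite[Theorem~1.3]{Z}).

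Since $\overline A$ is covered by countably many balls on each of which $\Delta f$ is bounded from above, it suffices to work in one ball $D$ where $\Delta f\le\kappa$. Put
\[w:=c-U^\lambda-f,\qquad u:=\max(w,0).\]
The functions $\widetilde w:=w+\kappa|x|^2/(2n)$ and $\widetilde u:=u+\kappa|x|^2/(2n)$ are subharmonic in $D$, and $\widetilde w\le\widetilde u$. Moreover, $\Delta\widetilde w\ge c_n\lambda$, where $c_n:=(n-2)s_n$. Let $\omega:=\Delta\widetilde u$.

At $\lambda$-a.e.\ $x\in D$ we have $w(x)=u(x)=0$. At such a point, (\ref{Jen}) gives
\[c_n\int_0^r\frac{\lambda(B(x,t))}{t^{n-1}}\,dt\le\int_0^r\frac{\omega(B(x,t))}{t^{n-1}}\,dt<\infty\]
for all small $r$. Thus $\lambda(B(x,t))/\omega(B(x,t))$ cannot tend to $\infty$ as $t\to0$. By the differentiation theorem for Radon measures \cite[Theorem~2.12]{Mat}, $\lambda|_D$ is absolutely continuous with respect to $\omega$, and hence with respect to $\omega|_{\{u=0\}}$.

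By Theorem~\ref{th-sub}(b), $\lambda^{\rm sing}|_D$ is therefore concentrated on $X_{d_n}(\omega)$, and so is $\lambda|_D$ if $\kappa=0$. It remains to use (\ref{Xd}).\qed

\section{On possible extensions}
We do not claim that $d_n$ is optimal for $n\ge3$. In view of \cite{W,LVV},
\[8/9<b_3<1,\qquad5/6<b_n<1\text{ \ for }n\ge4,\]
and the exact values remain unknown. The test functions $\Phi_y$ in Lemma~\ref{l-abp} were chosen because they lead to explicit formulas, and other families may give somewhat better constants.

Our argument uses the locality of the Laplacian, and it does not cover the Riesz kernels $|x-y|^{\alpha-n}$ of order $\alpha\ne2$ treated in \cite{Z}. For $\alpha<2$, the last assertion of Theorem~\ref{th-gauss} has no analogue, because the capacitary measure of a ball is then absolutely continuous \cite[Section~II.3.13]{L}. It would be of interest to know whether the bound $d_n$ holds for the capacitary measures of all compact sets when $\alpha>2$.

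\end{document}
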